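\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[The boundary energy of the sine-Gordon model]{The boundary sine-Gordon model: factorization, zeros and Zamolodchikov's boundary energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sine-Gordon model on a half-infinite cylinder, with a cosine interaction both in the bulk and on the boundary, in the full range $0<\beta^2<4\pi$ where Wick ordering suffices to define it. Al.~Zamolodchikov predicted an exact formula for the boundary energy in terms of the couplings. We prove this formula, together with its Dirichlet counterpart, up to one additive constant that is the same for all the boundary conditions. In particular we obtain the exact charge of the double layer of the two-dimensional Coulomb gas at an electrode of any potential.

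The formula comes from a result at finite circumference: the partition function factorizes in the two boundary parameters, and each factor is an entire function whose zeros lie on a line, modulo periodicity, and solve Bethe equations.
\end{abstract}

\maketitle

\section{Introduction}

Section \ref{sec:background} describes the model and the prediction we are concerned with. Our results on the boundary energy are stated in Section \ref{sec:results}, and the finite volume result behind them in Section \ref{sec:finite}. Section \ref{sec:outline} explains how the proof is organized and where its ingredients come from.

\subsection{Background on the sine-Gordon model with a boundary}\label{sec:background}

The boundary sine-Gordon model is a random field $\varphi$ on a half-plane or half-cylinder with formal weight
\begin{equation}\label{eq:formal}
\exp\Big(-\frac1{16\pi g}\int|\nabla\varphi|^2+\mu\int(e^{i\varphi}+e^{-i\varphi})+\int_{\partial}(a_+e^{i\varphi/2}+a_-e^{-i\varphi/2})\Big).
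\end{equation}
Here $g=\beta^2/8\pi$ in the usual notation, and the exponentials are imaginary multiplicative chaos distributions. The weight is positive when $a_-=\overline{a_+}$. Ghoshal and A.~Zamolodchikov \cite{GZ} argued that the model is integrable for all $a_\pm$ and found a two-parameter family of reflection amplitudes. This left the problem of expressing physical quantities through the couplings in \eqref{eq:formal}.

An answer was proposed by Al.~Zamolodchikov in unpublished work, recorded in \cite[(3.2)--(3.4), (3.14)]{BPT}. Set
\begin{equation}\label{eq:constants}
\rho=\frac1{1-g},\qquad \kappa=\sqrt{\frac{\mu}{\sin\pi g}},\qquad
M=\frac{2\,\Gamma(\frac{\rho-1}2)}{\sqrt\pi\,\Gamma(\frac\rho2)}\Big(\frac{\pi\mu\,\Gamma(1-g)}{\Gamma(g)}\Big)^{\rho/2}.
\end{equation}
The number $M$ is the soliton mass predicted in \cite{Zam}; for us \eqref{eq:constants} is its definition. Write
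\begin{equation}\label{eq:uv}
a_\pm=\kappa\cosh(u\pm v).
\end{equation}
Up to a common sign of $a_\pm$, which plays no role, all positive weights are obtained from $u\in\R$ and $v\in i[-\frac\pi2,\frac\pi2]$. The predicted free energies per unit length of boundary, for \eqref{eq:formal} and for the Dirichlet condition $\varphi=-2iv$, are\footnote{The bulk coupling of \cite{BPT} is our $2\mu$, and the parameters $\lambda,\vartheta,\eta$ used there are given by $\rho=1+1/\lambda$, $u=g\vartheta$, $v=ig\eta$.}
\begin{equation}\label{eq:prediction}
\mathcal E(u,v)=\mathcal E_*-\frac{M(\cosh\rho u+\cosh\rho v)}{2\sin(\pi\rho/2)},\qquad
\mathcal E^D(v)=\mathcal E_*-\frac{M\cosh\rho v}{2\sin(\pi\rho/2)}.
\end{equation}
The explicit constant $\mathcal E_*$ does not depend on the boundary condition.

There is much evidence for \eqref{eq:prediction}. Bajnok, Palla and Tak\'acs \cite{BPT} obtained it by a formal continuation of the thermodynamic Bethe ansatz, compared it with the expectation values conjectured in \cite{FZZ}, and tested it numerically. Spin chain calculations are found in \cite{LMSS,AN}. In the language of the Coulomb gas, special cases are the surface tensions predicted by \v Samaj and Jancovici \cite{SJ} at a metal wall and by \v Samaj \cite{Sam} at a dielectric wall.

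Much less has been proved. The bulk model goes back to Fr\"ohlich \cite{Fro}, and its solution at the free fermion point $g=\frac12$ was made rigorous in \cite{BW}. Without the bulk interaction, the boundary model was renormalized in \cite{LRV}, and for $g<\frac12$ its partition function was expanded explicitly in \cite{FLS}. We know of no earlier proof of the dependence on $u$ or $v$ in \eqref{eq:prediction} for any $\mu>0$ and $0<g<\frac12$.

\subsection{Main results on the boundary energy}\label{sec:results}

Throughout, $0<g<\frac12$, so that $1<\rho<2$. We define the partition functions by their Coulomb gas expansions, which fixes all normalizations. For a finite list of points $z_j\in\C/R\Z$ with charges $\varepsilon_j=\pm1$, put
\[
\Delta=\mathbf 1\Big\{\sum_j\varepsilon_j=0\Big\}\prod_{j<k}\Big|\frac R\pi\sin\frac{\pi(z_j-z_k)}R\Big|^{2g\varepsilon_j\varepsilon_k}.
\]
Let $C_L=\{\zeta=x+it\in\C/R\Z:0<t<L\}$. The partition function of \eqref{eq:formal} on the half-cylinder $C_\infty$, with the bulk interaction restricted to $C_L$, is
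\begin{equation}\label{eq:Z}
Z_L(\mu,a_+,a_-)=\sum_{n,N\ge0}\frac{\mu^n}{n!\,N!}\sum_{\sigma\in\{\pm\}^n}\sum_{\sigma'\in\{\pm\}^N}\prod_{k}a_{\sigma'_k}\int_{C_L^n}\int_{[0,R]^N}\Delta\,dx\,d^2\zeta .
\end{equation}
Here the list consists of $(\zeta_j,\sigma_j)$, $(\bar\zeta_j,\sigma_j)$ and $(x_k,\sigma_k')$. The Dirichlet partition function is
\begin{equation}\label{eq:ZD}
Z_L^D(\mu,v)=\sum_{n\ge0}\frac{\mu^n}{n!}\sum_{\sigma\in\{\pm\}^n}e^{2v\sum_j\sigma_j}\int_{C_L^n}\Delta^D\,d^2\zeta,
\end{equation}
where $\Delta^D$ is $\Delta$ for the list $(\zeta_j,\sigma_j)$, $(\bar\zeta_j,-\sigma_j)$. We compare both with the Neumann boundary condition $a_\pm=0$. With $a_\pm$ as in \eqref{eq:uv} and $L\to\infty$ through the integers, let
\begin{equation}\label{eq:bd}
b(u,v)=\lim_{L\to\infty}\frac{Z_L(\mu,a_+,a_-)}{Z_L(\mu,0,0)},\qquad
d(v)=\lim_{L\to\infty}\frac{Z^D_L(\mu,v)}{Z_L(\mu,0,0)} .
\end{equation}
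These limits exist and are entire by Lemma \ref{lem:transfer}. The Neumann condition is $(u,v)=(0,i\pi/2)$. Thus \eqref{eq:prediction} predicts the growth rates of $b$ and $d$ as $R\to\infty$, and our two main theorems confirm them. Write
\[
\Lambda=\frac{RM}{2\sin(\pi\rho/2)}.
\]

\begin{theorem}\label{th:main}
Let $\mu>0$ and $\gamma_0<\pi/2$. There is $c>0$ such that, as $R\to\infty$,
\[
b(u,v)=\frac12\exp\Big(\Lambda\Big[\cosh\rho u+\cosh\rho v-1-\cos\frac{\pi\rho}2\Big]\Big)\big(1+O(e^{-cR})\big),
\]
uniformly for $|\Im u|,|\Im v|\le\gamma_0$. For $v=\pm i\pi/2$ the same holds without the factor $\frac12$.
\end{theorem}

For example, when $a_\pm=a$ is real and small, the limit of $R^{-1}\log b$ is $M\rho|a|/(2\kappa)+O(a^2)$. So the boundary has a first order transition at $a=0$.

\begin{theorem}\label{th:dirichlet}
Under the same assumptions, uniformly for $|\Im v|\le\gamma_0$,
\[
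\frac{d(v)}{d(0)}=e^{\Lambda(\cosh\rho v-1)}\big(1+O(e^{-cR})\big),\qquad \log d(0)=-\Lambda\cos\frac{\pi\rho}2+O(1).
\]
\end{theorem}

For real $v$, \eqref{eq:ZD} describes the two-component plasma at inverse temperature $4g$ next to an electrode, with potential difference $v/(2g)$. Differentiating, we find that the mean charge of the gas per unit length of the electrode tends to
\[
\frac{M\rho\sinh\rho v}{4\sin(\pi\rho/2)}.
\]
The second formula of the theorem gives the difference between the surface tensions at a metal and at a dielectric wall.

Together the theorems prove \eqref{eq:prediction} for differences of boundary energies. They do not determine the common constant $\mathcal E_*$, which cancels in \eqref{eq:bd}. We also make no claim about reflection amplitudes or about $g\ge\frac12$.

\subsection{Main result at finite circumference}\label{sec:finite}

The additive form of \eqref{eq:prediction} is already exact before $R$ is sent to infinity.

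\begin{theorem}\label{th:finite}
For all $\mu,R>0$ there are numbers $0<x_1<x_2<\cdots$ such that
\[
b(u,v)=\frac{Q(u)Q(v)}{Q(0)},\qquad \frac{d(v)}{d(0)}=\frac{Q(v)}{Q(0)},\qquad\text{where}\quad Q(u)=\prod_{j\ge1}\Big(1+\frac{\cosh^2u}{\sinh^2x_j}\Big).
\]
The $x_j$ are exactly the positive solutions of $Q(x+\frac{i\pi}2+i\pi g)=-Q(x+\frac{i\pi}2-i\pi g)$.
\end{theorem}

In particular, at a grounded electrode the total charge of the gas has the law of a sum of independent $\{-1,0,1\}$-valued variables, the $j$th of which takes each value $\pm1$ with probability $(2\cosh x_j)^{-2}$.

\subsection{Outline of the article}\label{sec:outline}

Section \ref{sec:prelim} contains the estimates that allow us to work term by term with Coulomb gas series. They rest on Onsager's inequality \cite{Ons} and the nearest neighbour argument of Gunson and Panta \cite{GP}, in the form developed for imaginary chaos by Junnila, Saksman and Webb \cite{JSW}.

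In Section \ref{sec:baxter} we insert a line of matrix-valued charges into the gas and show that it can be moved freely. This yields Baxter's equation and the factorization. Such lines are known in physics as transfer matrices or perturbed topological defects \cite{BLZ,Run,BR}, and the idea of changing a boundary condition by fusing it with a defect appears in \cite{BS}.

Baxter's equation has many solutions, and in Section \ref{sec:zeros} we single out the right one by locating its zeros. The main step is a bound on two rays in the complex plane of the boundary coupling, where the boundary interaction becomes a unitary evolution. Section \ref{sec:large} treats large $R$ by the counting function method of \cite{DDV}. The resulting function $Q$ is the vacuum $Q$-function of the physics literature, see e.g.\ \cite{LZ}. None of the predictions just cited is assumed in the proofs. Two auxiliary estimates are proved in Appendix \ref{app}.

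\section{Preliminaries: Coulomb integrals and the transfer operator}\label{sec:prelim}

In this section we show that \eqref{eq:Z}--\eqref{eq:bd} make sense and record two correlation inequalities. Rescaling the circumference to $2\pi$ multiplies $\mu$ by $(R/2\pi)^{2-2g}$ and $a_\pm$ by $(R/2\pi)^{1-g}$, and leaves $u,v,\Lambda$ unchanged. \emph{From now on $R=2\pi$}, and the limit of large circumference is $\mu\to\infty$.

\subsection{Coulomb integrals and imaginary chaos}

All the convergence we need follows from one estimate, proved in Appendix \ref{app}.

\begin{lemma}\label{lem:onsager}
Consider $n$ particles. Each is either a pair of points $\zeta,\bar\zeta$ with $\zeta\in C_L$, or a single point on a prescribed horizontal circle. For any choice of the charges of the points, the integral of $\Delta$ over all positions is at most $C^nn^{gn}$. The constant depends only on $L$ and $g$, and is locally uniform in $g\in(0,\frac12)$.
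\end{lemma}

Hence \eqref{eq:Z} and \eqref{eq:ZD} are entire in their parameters and continuous in $g$. Applied with a slightly larger $g$, the lemma also shows that $\Delta$ is uniformly integrable as the circles vary.

Define a Markov process of random distributions on the circle by
\[
\varphi_t(x)=X_t+\sum_{k\ge1}\sqrt{4g/k}\,\big(\xi_k(t)\cos kx+\xi_k'(t)\sin kx\big).
\]
Here $X$ is a Brownian motion on $\R/4\pi\Z$ with variance $4gt$, the $\xi_k,\xi'_k$ are Ornstein--Uhlenbeck processes with rate $k$ and stationary law $N(0,1)$, and all are independent. Let $\nu$ be the stationary law. We write $\E^N$ when $X_0$ is uniform and $\xi_k(0),\xi_k'(0)$ are $N(0,2)$, which gives the Neumann free field. We write $\E^\chi$ when $\varphi_0$ is the real constant $\chi$.

Let $V_\pm=\lim_{r\to0}r^{-2g}e^{\pm i\varphi^{(r)}}$, where $\varphi^{(r)}$ is the circle average of radius $r$. Let $B=e^{iX_0/2}\int_0^{2\pi}{:}e^{i(\varphi_0-X_0)/2}{:}\,dx$, and set
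\[
U_L=\int_{C_L}(V_++V_-),\qquad F=\exp(a_+B+a_-\overline B).
\]
These chaoses exist, and their moments are given by the formal Gaussian computation, as in \cite[Sections 3.1--3.2]{JSW}. Lemma \ref{lem:onsager} allows $U_L$ to extend up to $t=0$. To identify the moments, use
\begin{equation}\label{eq:modes}
\big|2\sin\tfrac{\delta+iy}2\big|=e^{|y|/2}\big|1-e^{i\delta-|y|}\big|,\qquad
\sum_{j<k}\varepsilon_j\varepsilon_k|\Im(z_j-z_k)|=-\int_\R\Big(\sum_{\Im z_j>y}\varepsilon_j\Big)^2dy,
\end{equation}
the second formula being valid for neutral lists. The factors $e^{|y|/2}$ come from $X$ and the others from the modes $k\geq1$. If $h$ denotes the harmonic extension of $\varphi_0$ that is bounded at infinity, we get
\begin{equation}\label{eq:conditional}
\E[U_L^n\mid\varphi_0]=\sum_\sigma\int_{C_L^n}\Delta^D\prod_je^{i\sigma_jh(\zeta_j)}\,d^2\zeta .
\end{equation}
So $U_L$ has all exponential moments, uniformly in $\varphi_0$. The variable $|B|$ has all exponential moments too, and
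\[
Z_L(\mu,a_+,a_-)=\E^N[Fe^{\mu U_L}],\qquad Z_L^D(\mu,i\chi/2)=\E^\chi[e^{\mu U_L}].
\]

\subsection{The half-infinite cylinder}

\begin{lemma}\label{lem:transfer}
Let $\mu\ge0$. There are $\lambda>0$ and a positive $\Omega\in L^2(\nu)$ such that, for every $\Theta\in L^2(\nu)$, both
\[
\E^N[Fe^{\mu U_L}\Theta(\varphi_L)]\qquad\text{and}\qquad\E^\chi[e^{\mu U_L}\Theta(\varphi_L)]
\]
have the form $\lambda^L(c\int\Omega\Theta\,d\nu+o(1))$. The constant $c$ depends on the boundary condition but not on $\Theta$, and is positive for positive weights. The ratios in \eqref{eq:bd} converge locally uniformly for $a_\pm,v\in\C$ and $\mu$ in a complex neighbourhood of $[0,\infty)$. For $g$ in a compact set and $\mu$ small enough, the convergence is also uniform in $g$.
\end{lemma}

\begin{proof}
Let $Sf(\varphi_0)=\E[e^{\mu U_1}f(\varphi_1)\mid\varphi_0]$. Its kernel with respect to $\nu$ is $k\cdot\E[e^{\mu U_1}\mid\varphi_0,\varphi_1]$, where $k$ is the product of a heat kernel and Mehler kernels. The cube of a Mehler kernel with correlation $r<\frac12$ has integral $(1-r^2)^{-1}(1-4r^2)^{-1/2}$. As $e^{-1}<\frac12$, we have $k\in L^3(\nu\otimes\nu)$. By the Jensen and Cauchy--Schwarz inequalities, $S$ is Hilbert--Schmidt and entire in $\mu$.

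For real $\mu$ the kernel is strictly positive, and it is symmetric by time reversal. So $S$ has a simple eigenvalue $\lambda$, strictly larger than the modulus of all others, with a positive eigenfunction $\Omega$. The gap persists for nearby complex $\mu$. For small $\mu$ it is locally uniform in $g$, by perturbation from $\mu=0$.

Under $\E^N$ the modes of $\varphi_1$ have variances $1+e^{-2k}$, and under $\E^\chi$ they have variances $1-e^{-2k}$. In both cases the law of $\varphi_1$ has a density in $L^3(\nu)$. By H\"older's inequality, $f\mapsto\E[Wf(\varphi_1)]$ is then a bounded functional on $L^2(\nu)$ for every $W\in L^4$. Apply it to $f=S^{L-1}\Theta$, with $W=Fe^{\mu U_1}$ or $W=e^{\mu U_1}$.

To treat complex $v$, Girsanov's theorem gives $Z_L^D(\mu,i\chi/2)=\E^0[W_\chi\,(S^{L-1}1)(\varphi_1)]$, where $X$ is lifted to $\R$ and
\[
W_\chi=\exp\Big(\frac{\chi X_1}{4g}-\frac{\chi^2}{8g}+\mu\sum_{\sigma}\int_{C_1}e^{i\sigma\chi(1-t)}V_\sigma\Big).
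\]
Both sides are entire in $\chi$, so the same argument applies for all $\chi\in\C$.
\end{proof}

\subsection{Correlation inequalities}

Set
\[
P_{\mu,L}(a)=\frac{Z_L(\mu,a,a)}{Z_L(\mu,0,0)},\qquad P_\mu=\lim_{L\to\infty}P_{\mu,L},\qquad D_\mu=d(0).
\]
The function $P_\mu$ is even and entire, has nonnegative Taylor coefficients, and $P_\mu(0)=1$. The number $D_\mu$ is positive and continuous in $\mu\geq0$, and $D_0=1$.

\begin{lemma}\label{lem:ginibre}
For $a\ge0$, the quantity $P_{\mu,L}(a)$ is nondecreasing in $L$. For $0\le\mu\le\mu'$,
\begin{equation}\label{eq:ginibre}
1\le \frac{P_{\mu'}(a)}{P_\mu(a)}\le \frac{D_{\mu'}}{D_\mu} .
\end{equation}
\end{lemma}

\begin{proof}
We use the duplication argument of \cite{Gin,FP,MMP}. Allow any nonnegative step function of $t$ as bulk coupling, and let $U$ be the integral of $V_++V_-$ over a horizontal band. Denote by $\langle\cdot\rangle_a$ and $\langle\cdot\rangle_D$ the normalized interacting expectations with $a_\pm=a$ and with $\varphi_0=0$. The lemma follows by integrating, with respect to the coupling, the inequalities
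\[
\langle U\rangle_0\le\langle U\rangle_a\le\langle U\rangle_D .
\]
To prove them we may replace the chaoses by their conditional expectations given $X_0$ and finitely many Gaussian coordinates. These are integrals of ordinary cosines against positive weights, and Jensen's inequality justifies the passage to the limit.

Write two independent copies of the free field as $\psi+\psi'$ and $\psi-\psi'$, with $\psi,\psi'$ independent and identically distributed. For deterministic $h$,
\begin{align*}
\cos(\psi-\psi')+\cos(\psi+\psi'+h)&=2\cos(\psi+\tfrac h2)\cos(\psi'+\tfrac h2),\\
\cos(\psi-\psi')-\cos(\psi+\psi'+h)&=2\sin(\psi+\tfrac h2)\sin(\psi'+\tfrac h2).
\end{align*}
For the first inequality take Neumann fields and $h=0$, and note that $\cos\frac{\psi-\psi'}2$ is also a sum of terms $f(\psi)f(\psi')$. On expanding the exponentials, $\langle U\rangle_a-\langle U\rangle_0$ becomes a sum of integrals of squares. For the second, condition on $\varphi_0$, take Dirichlet fields, and let $h$ be the harmonic extension of $\varphi_0$. The same expansion bounds the conditional interacting expectation of $U$ by $\langle U\rangle_D$.
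\end{proof}

With these tools in place we turn to the algebraic part of the proof.

\section{Baxter's equation and factorization}\label{sec:baxter}

The goal of this section is to prove the factorization in Theorem \ref{th:finite}. We add a line of charges at height $s$, prove that the partition function does not change when the line is moved from $s=0$ to $s=L$, and evaluate it at both ends.

\subsection{A movable line of charges}

Let $q=e^{i\pi g}$ and
\[
H=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad E_+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad E_-=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad \Pi_\sigma=E_\sigma E_{-\sigma}.
\]
For $\mu>0$ and $u\in\C$ put
\begin{equation}\label{eq:alpha}
\alpha=i\kappa\sin(\pi g)\,e^{-u},\qquad\alpha'=-i\kappa\sin(\pi g)\,e^{u},\qquad\text{so that}\quad\alpha\alpha'=\mu\sin\pi g .
\end{equation}
We treat \eqref{eq:Z} and \eqref{eq:ZD} together, setting $\eta=1$ for the first and $\eta=-1$ for the second. For now $a_\pm$ and $v$ are unrelated to $u$.

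Fix $s\in[0,L]$. A particle has an angle $x\in[0,2\pi)$, a sign $\sigma$ and one of four types. It contributes charged points and a matrix as follows.
\[
\begin{array}{lll}
\text{type}&\text{points}&\text{matrix}\\ \hline
\text{bulk, at }\zeta=x+it\in C_L&(\zeta,\sigma),\ (\bar\zeta,\eta\sigma)&\mu\,q^{(\eta+\sgn(s-t))\sigma H}\\
\text{boundary (only if }\eta=1)&(x,\sigma)&a_\sigma q^{\sigma H}\\
\text{upper line}&(x+is,\sigma)&\alpha E_\sigma\\
\text{lower line}&(x-is,\eta\sigma)&\alpha'E_{-\sigma}
\end{array}
\]
If $\eta=-1$ we also multiply the bulk matrices by $e^{2\sigma v}$ and the line matrices by $e^{\sigma v}$.

The weight $W_s$ of a configuration is zero unless its list of points is neutral. Otherwise it is the product of the following factors:
\begin{itemize}
\item the trace of the product of the matrices, with larger angles to the left;
\item $(2\sin\frac{z-z'}2)^{2g\varepsilon\varepsilon'}$, with the principal branch, for each pair of points $(z,\varepsilon),(z',\varepsilon')$ with $\Re z>\Re z'$;
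\item $(2\sinh t)^{2g\eta}$ for each bulk particle.
\end{itemize}
The product of the last two kinds of factors has modulus $\Delta$. The weight does not change when an angle passes from $0$ to $2\pi$, because the trace is cyclic. Let $I(s)$ be the sum over $n$ of $1/n!$ times the sum and integral of $W_s$ over configurations of $n$ labelled particles. It converges absolutely by Lemma \ref{lem:onsager}.

\begin{proposition}\label{prop:slide}
We have $I(0)=I(L)$.
\end{proposition}

\begin{proof}
We prove this separately for each total number of points. By Lemma \ref{lem:onsager}, the two contributions are analytic in $g$ near $(0,\frac12)$. We may therefore take $g$ so small that the bound
\[
|W_s|\le C\prod_{\text{bulk}}t_j^{-2g}\prod_{j<k}\big|\sin\tfrac{x_j-x_k}2\big|^{-8g}
\]
is integrable. Fix distinct heights $t_j$ and integrate over the angles. By dominated convergence, the result is continuous in $s\in[0,L]$ apart from jumps at $s=t_j$. At such a jump the matrix of the $j$th bulk particle increases by
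\begin{equation}\label{eq:jump}
\mu\big(q^{(\eta+1)\sigma H}-q^{(\eta-1)\sigma H}\big)=2i\mu\sin(\pi g)\,\big(q^\eta\Pi_\sigma-q^{-\eta}\Pi_{-\sigma}\big).
\end{equation}
Here and below we omit the common factor $e^{2\sigma v}$ present for $\eta=-1$.

Between the jumps, $\partial_sW_s=i(\partial_+-\partial_-)W_s$ wherever all angles are distinct. Here $\partial_+$ is the sum of the angular derivatives of the upper line particles, and $\partial_-$ that of the lower ones. These rigid rotations preserve the factors between two upper or two lower particles. So the derivatives are $O(|W_s|)$, locally uniformly in $s\notin\{0,t_1,t_2,\dots\}$. We can thus integrate by parts, and are left with the discontinuities of $W_s$ when a line particle passes the angle of a particle of another type. Let $\delta$ be the angle of the former minus that of the latter. For two points with $\Im z>\Im z'$, the pair factor has phase $q^{\pm\varepsilon\varepsilon'}$ as $\Re(z-z')\to0\pm$. There are three cases.

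(a) An upper particle of sign $\sigma$ passes a bulk or boundary particle whose matrix is a multiple of $q^{k\sigma'H}$. By the table, the total phase as $\delta\to0\pm$ is $q^{\pm k\sigma\sigma'}$. Since
\[
q^{k\sigma\sigma'}E_\sigma\, q^{k\sigma'H}=q^{-k\sigma\sigma'}q^{k\sigma'H}E_\sigma,
\]
there is no discontinuity. For a lower particle the phase is $q^{\mp k\sigma\sigma'}$ and the matrix is $E_{-\sigma}$, with the same conclusion.

(b) An upper and a lower particle of opposite signs pass. The weight vanishes on both sides, since $E_\sigma^2=0$.

(c) An upper particle passes a lower particle of the same sign $\sigma$. Their two points form a bulk particle at height $s$, and the discontinuity is the weight in which that particle has the matrix $\alpha\alpha'(q^\eta\Pi_\sigma-q^{-\eta}\Pi_{-\sigma})$. As $(\partial_+-\partial_-)\delta=2$, the integration by parts multiplies this by $-2i$.

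Now integrate over $s$ and the heights, and sum over labels. The jumps \eqref{eq:jump} and the terms (c) are both sums over configurations with one marked bulk particle at the height of the line. They cancel because $\alpha\alpha'=\mu\sin\pi g$.
\end{proof}

\subsection{The line at the far end}

\begin{proposition}\label{prop:far}
There is an entire function $u\mapsto\Theta_u\in L^2(\nu)$, independent of $L$ and of the boundary condition, such that
\[
I(L)=\E^N[Fe^{\mu U_L}\Theta_u(\varphi_L)]\quad(\eta=1),\qquad I(L)=\E^\chi[e^{\mu U_L}\Theta_u(\varphi_L)]\quad(\eta=-1,\ v=i\chi/2).
\]
\end{proposition}

\begin{proof}
Let $\omega(\delta)=\pi\sgn\delta-\delta$. If $z-z'=\delta+iy$ with $y>0$, the pair factor equals
\begin{equation}\label{eq:pair}
e^{ig\varepsilon\varepsilon'\omega(\delta)}\;e^{g\varepsilon\varepsilon'y}\;(1-e^{i\delta-y})^{2g\varepsilon\varepsilon'}.
\end{equation}
Put $c_j=1$ for upper and $c_j=-1$ for lower line particles. The trace is a sum over step functions $\varsigma$ on the circle, with values $\pm1$, that jump by $2c_j\sigma_j$ at the line particles. In particular the upper and the lower particles have the same total sign, say $m$. With $\bar\varsigma=\frac12\int_0^{2\pi}\varsigma$, and with $\varsigma=0$ at its jumps, we have
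\begin{equation}\label{eq:saw}
\sum_{j\text{ on the line}}c_j\sigma_j\,\omega(x_j-x)=\bar\varsigma-\pi\varsigma(x).
\end{equation}

We collect the first factors in \eqref{eq:pair} and the powers of $q^H$. Among bulk and boundary particles these first factors cancel in conjugate pairs. Summing \eqref{eq:saw} over the lower particles, and using that $\omega$ is odd, shows that the upper--lower pairs give $e^{i\eta gm\bar\varsigma}$.

If $\eta=1$, a bulk or boundary point of charge $\varepsilon$ at angle $x$ receives $e^{ig\varepsilon(\bar\varsigma-\pi\varsigma(x))}$ from the line and $q^{\varepsilon\varsigma(x)}$ from the trace. These charges add up to $-2m$, so together they give $e^{-2igm\bar\varsigma}$. If $\eta=-1$, the two points of a bulk particle receive opposite phases, and its matrix is scalar. In both cases the total phase is $e^{-igm\bar\varsigma}$.

Let $\varphi^\pm$ be the positive and negative frequency parts of a field on the circle with zero mode $X$. Define $\Theta_u$ as the sum and integral, over configurations of $N_+$ upper and $N_-$ lower particles and over $\varsigma$, of
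\[
\frac{\alpha^{N_+}\alpha'^{N_-}}{N_+!\,N_-!}\,e^{-igm\bar\varsigma}\prod_{j<k,\ c_j=c_k}\big|2\sin\tfrac{x_j-x_k}2\big|^{2g\sigma_j\sigma_k}\;e^{imX}\,{:}\exp\Big(i\sum_j\sigma_j\varphi^{c_j}(x_j)\Big){:}\,.
\]
Wick ordering is with respect to $\nu$, and each integral is the limit as $r\to0$ of the one in which the $k$th mode is damped by $e^{-kr}$. Under $\nu$, the covariance of $\varphi^+(x)$ and $\varphi^-(x')$ is $-2g\log(1-e^{i(x-x')})$, and that of $\varphi^\pm$ with itself is zero. So the integrand for the squared norm of a term is bounded by a product of two factors $\Delta$, for neutral lists of $2N_+$ and $2N_-$ points on circles, up to a factor tending to $1$ as $r\to0$. By Lemma \ref{lem:onsager} the limit exists in $L^2(\nu)$ and has norm at most
\[
2\prod_\pm\frac{(C(|\alpha|+|\alpha'|))^{N_\pm}N_\pm^{gN_\pm}}{N_\pm!}.
\]
Thus $\Theta_u$ is entire.

Finally we compute the expectations in the statement term by term. The covariance of $\varphi_L^\pm(x)$ and $\varphi_t(x')$ is
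\[
-2g\log(1-e^{\pm i(x-x')-(L-t)})-2g\eta\log(1-e^{\pm i(x-x')-(L+t)}).
\]
This produces the third factors in \eqref{eq:pair}; for two line particles, Wick ordering leaves only the second term. By \eqref{eq:modes}, the zero mode produces the second factors and the neutrality condition.
\end{proof}

\subsection{The line at the boundary}

Define the entire function $\tau(u)=\int\Omega\Theta_u\,d\nu\big/\!\int\Omega\,d\nu$.

\begin{proposition}\label{prop:baxter}
Each of the functions $f=b(\cdot,v)$ and $f=d$ is even, is $i\pi$-periodic, and satisfies
\begin{equation}\label{eq:baxter}
f(u+i\pi g)+f(u-i\pi g)=\tau(u)f(u).
\end{equation}
Moreover, $\tau(x+i\pi/2)\ge2$ for all real $x$.
\end{proposition}

\begin{proof}
Evenness follows by reversing all charges. Periodicity is clear for $d$. It holds for $b$ because neutrality forces the number of boundary particles to be even.

At $s=0$ the scalar factors multiply to $\Delta$. If $\eta=1$, the bulk matrices are scalar and the line particles become boundary particles. So $I(0)$ is the series \eqref{eq:Z} with $\prod a_{\sigma'_k}$ replaced by the trace of the ordered product of the matrices
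\[
A_\sigma=a_\sigma q^{\sigma H}+\alpha E_\sigma+\alpha'E_{-\sigma}.
\]
Let $a_\pm$ be given by \eqref{eq:uv}, with the same $u$ as in \eqref{eq:alpha}. A direct computation shows that $(1,-e^{-v})^T$ is an eigenvector of both $A_\pm$, with eigenvalues $\kappa\cosh(u+i\pi g\pm v)$. Since $\Tr A_\pm=2a_\pm\cos\pi g$, the other diagonal entries in the common triangular form are $\kappa\cosh(u-i\pi g\pm v)$. Hence $I(0)$ is the sum of the partition functions \eqref{eq:Z} at $(u+i\pi g,v)$ and $(u-i\pi g,v)$. Propositions \ref{prop:slide} and \ref{prop:far} and Lemma \ref{lem:transfer} now give \eqref{eq:baxter} for $b$.

If $\eta=-1$, a line point of charge $+1$ carries the total matrix $(\alpha e^v+\alpha'e^{-v})E_+$, which vanishes when $u=v$. A nonzero trace needs equally many $E_+$ and $E_-$, so only configurations without line particles remain. If the signs of the bulk particles add up to $m$, they give $e^{2mv}\Tr q^{-2mH}$. Thus $I(0)=Z^D_L(\mu,v+i\pi g)+Z_L^D(\mu,v-i\pi g)$. This proves \eqref{eq:baxter} for $d$ on the imaginary axis, and hence everywhere.

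Finally take $\eta=1$, $a_\pm=0$ and $u=x+i\pi/2$. Then $\alpha,\alpha'>0$, so every term of $I(0)$ is nonnegative. The terms without line particles sum to $2Z_L(\mu,0,0)$. Letting $L\to\infty$ gives $\tau(u)\ge2$.
\end{proof}

From now on we write $Q(u)=b(u,0)=P_\mu(\kappa\cosh u)$.

\begin{proposition}\label{prop:factor}
We have $b(u,v)=Q(u)Q(v)/Q(0)$ and $d(v)/d(0)=Q(v)/Q(0)$.
\end{proposition}

\begin{proof}
Suppose first that $g$ is irrational, and let $f$ be as in Proposition \ref{prop:baxter}. The Wronskian $f(u+i\pi g)Q(u)-f(u)Q(u+i\pi g)$ has the periods $i\pi$ and $i\pi g$, so it is constant. By evenness it vanishes at $u=-i\pi g/2$. Therefore $f/Q$ has the same two periods and is constant. Since $b(0,v)=Q(v)$, both identities follow.

For small $\mu$, both sides are continuous in $g$ by Lemma \ref{lem:transfer}. So for rational $g$ the identities hold when $\mu$ is small, and then for all $\mu>0$ by analyticity.
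\end{proof}

It remains to determine the single function $Q$, and we start with its zeros.

\section{The location of the zeros}\label{sec:zeros}

In this section we prove that all zeros of $P_\mu$ are purely imaginary. We begin at $\mu=0$ and then increase $\mu$. The difficulty is to prevent other zeros from entering at infinity.

\subsection{The model without bulk interaction}

The next lemma is a case of the correspondence between Baxter functions and spectral determinants found in \cite{DT,BLZ2}. We give a direct proof.

\begin{lemma}\label{lem:massless}
All zeros of $P_0$ are imaginary. There is $C=C(g)$ such that, for $a\ge0$,
\[
C^{-1}\le P_0(a)e^{-Aa^\rho}\le C,\qquad\text{where}\quad A=\frac{\Gamma(1-\frac\rho2)\Gamma(\frac{\rho-1}2)}{\sqrt\pi}\Big(\frac{2\pi}{\Gamma(g)}\Big)^\rho .
\]
\end{lemma}

\begin{proof}
Put $y=(2\pi a/\Gamma(g))^2$ and $w(s)=\Gamma(s+g)^2/\Gamma(s+1)^2$. Fendley, Lesage and Saleur \cite[(2.7)]{FLS} evaluated the coefficients of $P_0$ from the Cauchy identity and the norms of Jack polynomials. After cancelling Gamma factors, their formula reads
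\begin{equation}\label{eq:FLS}
P_0(a)=\sum_{N\ge0}y^N\sum_{0\le n_1\le\dots\le n_N}\ \prod_{j=1}^Nw\big(n_j+(j-1)g\big).
\end{equation}
Since $g<\frac12$, the equation $\psi''=(e^x+ye^{gx})\psi$ has a solution asymptotic to the Bessel function $2K_0(2e^{x/2})$ as $x\to+\infty$. This solution is asymptotically linear as $x\to-\infty$. Let
\[
m(s)=\Gamma(s)^{-2}\int_\R\psi(x)e^{sx}\,dx\qquad(s>0).
\]
The same integral for $2K_0(2e^{x/2})$ equals $\Gamma(s)^2$. Hence $m$ is bounded, $m(\infty)=1$, and $m(0+)=-\psi'(-\infty)$. Two integrations by parts give $m(s)=m(s+1)+yw(s)m(s+g)$, and so
\[
m(s)=1+y\sum_{n\ge0}w(s+n)\,m(s+n+g).
\]
Iterating this at $s=0$ yields \eqref{eq:FLS}. Indeed, the remainder after $N$ steps is at most $\sup|m|$ times the modulus of the $N$th term of that convergent series. Thus $P_0(a)=-\psi'(-\infty)$.

If this vanishes, then $\psi$ is bounded and $\int(|\psi'|^2+e^x|\psi|^2+ye^{gx}|\psi|^2)\,dx=0$. So $y<0$. The two-sided bound is a Liouville--Green estimate, carried out in Appendix \ref{app}.
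\end{proof}

\subsection{A bound on two rays}

\begin{lemma}\label{lem:unitary}
If $\mu\ge0$ and $\arg a=\pm\pi/(2\rho)$, then $|Z_L(\mu,a,a)|\le Z_L^D(\mu,0)$. Consequently $|P_\mu(a)|\le D_\mu$ on these rays.
\end{lemma}

\begin{proof}
By conjugation we may assume that $a=i|a|e^{-i\pi g/2}$. Fix the bulk particles in \eqref{eq:Z} and set
\[
m=\sum_j\sigma_j,\qquad p_k=\sum_j\sigma_je^{ik\zeta_j},\qquad z_k=i\sqrt{2g/k}\,p_k,\qquad\psi(x)=-4g\Re\sum_{k\ge1}\frac{p_ke^{-ikx}}k .
\]
By \eqref{eq:modes}, the sum over the boundary particles equals $\Delta^De^{-2\|z\|^2}\,\Xi$, where $\|z\|$ is the $\ell^2$ norm and
\[
\Xi=\sum_Na^N\sum_{\sum\sigma'_j=-2m}\int_{0<x_1<\dots<x_N<2\pi}\prod_{j<k}\big|2\sin\tfrac{x_j-x_k}2\big|^{2g\sigma_j'\sigma_k'}\prod_je^{\sigma'_j\psi(x_j)}\,dx .
\]
It suffices to show that $|\Xi|\le e^{2\|z\|^2}$.

Let $\mathsf c_k,\mathsf c_k^*$ be the annihilation and creation operators of the bosonic Fock space, and let $|z\rangle=\exp(\sum z_k\mathsf c_k^*)|0\rangle$. On $\ell^2(\Z)$ let $\mathsf S(x)\mathbf e_n=e^{ig(2n+1)x}\mathbf e_{n+1}$. For $r>0$ put $\lambda_k=\sqrt{2g/k}\,e^{-kr/2}$ and
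\[
\mathsf V(x)=\mathsf S(x)\otimes\exp\Big(i\sum_k\lambda_ke^{ikx}\mathsf c_k^*\Big)\exp\Big(i\sum_k\lambda_ke^{-ikx}\mathsf c_k\Big).
\]
This is a constant multiple of a unitary operator and is strongly continuous in $x$. Hence the ordered exponential $\mathsf U_r$ of $i|a|(\mathsf V+\mathsf V^*)$ over $[0,2\pi]$ is unitary, and
\begin{equation}\label{eq:unitary}
\big|\big\langle \mathbf e_{-m}\otimes|{-z}\rangle,\ \mathsf U_r\,\mathbf e_m\otimes|z\rangle\big\rangle\big|\le e^{\|z\|^2}.
\end{equation}

Expand the matrix element in its Dyson series and normal order each term. The overlap of the two coherent states gives $e^{-\|z\|^2}$. Each particle gives a factor that converges uniformly to $e^{\sigma'_j\psi(x_j)}$ as $r\to0$. Each pair with $\delta=x_k-x_j>0$ gives $(1-e^{-r-i\delta})^{2g\sigma_j'\sigma_k'}$. The shifts give
\[
\prod_j\exp\Big(igx_j\Big(1+2\sigma_j'\big(m+\textstyle\sum_{k<j}\sigma_k'\big)\Big)\Big)=\prod_{j<k}e^{ig\sigma_j'\sigma_k'(x_k-x_j)} .
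\]
Now $(1-e^{-i\delta})e^{i\delta/2}=2i\sin\frac\delta2$ and $\sum_{j<k}\sigma_j'\sigma_k'=2m^2-N/2$. Since $i|a|e^{-i\pi g/2}=a$, the series tends term by term to $e^{-\|z\|^2}e^{2\pi igm^2}\,\Xi$. With \eqref{eq:unitary} this is the required bound.

To justify the limit, note that $\int\prod_{j<k}|1-e^{-r-i(x_k-x_j)}|^{2g\sigma_j'\sigma_k'}dx$, taken over $[0,2\pi]^N$, is a mixed moment of a smoothed chaos. That chaos can be realized as a conditional expectation of $e^{-iX_0/2}B$, by splitting each Gaussian mode into two independent parts. So the integral is at most $\E^N|B|^N\le C^NN^{gN}$, uniformly in $r$. The same bound for a slightly larger $g$ gives uniform integrability.
\end{proof}

\subsection{All bulk couplings}

Baxter's equation forces zeros that are close to the imaginary axis to lie on it. The argument resembles de Bruijn's theorem on narrowing strips of zeros \cite{dB}. Note first that by \eqref{eq:ginibre} and Lemma \ref{lem:massless},
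\begin{equation}\label{eq:growth}
|P_\mu(a)|\le P_\mu(|a|)\le CD_\mu e^{A|a|^\rho}.
\end{equation}
So $P_\mu$ has order less than one as a function of $a^2$. For $\mu>0$, Hadamard's theorem gives
\begin{equation}\label{eq:G}
G(w):=Q(w+\tfrac{i\pi}2)=P_\mu(i\kappa\sinh w)=\prod_j\frac{\sinh(w_j-w)\sinh(w_j+w)}{\sinh^2w_j},\qquad|\Im w_j|\le\tfrac\pi2 .
\end{equation}

\begin{lemma}\label{lem:contract}
Let $\mu>0$ and $\frac\pi4<\phi<\frac\pi2$. If $P_\mu$ has no zeros with $|\arg a|\le\phi$, then all its zeros are imaginary.
\end{lemma}

\begin{proof}
For $|\Im u|<\frac\pi2$ we have $|\arg\cosh u|\le|\Im u|$. Hence $y_*=\sup_j|\Im w_j|\le\frac\pi2-\phi<\frac\pi4$. Suppose that $y_*>0$. Choose a zero $w$ of $G$ with $y=\Im w\in(0,y_*]$ so close to $y_*$ that $\cos2y\cos2\pi g<\cos2y_*$.

For any of the zeros $w'=\pm w_j$, let $\ell(z)=4|\sinh(z-w')\sinh(z-\overline{w'})|^2$. Using $2|\sinh z|^2=\cosh(2\Re z)-\cos(2\Im z)$, we find
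\[
\ell(w+i\pi g)-\ell(w-i\pi g)=4\sin2y\,\sin2\pi g\,\big[\cosh(2\Re(w-w'))\cos(2\Im w')-\cos2y\cos2\pi g\big]>0.
\]
The zeros of $G$ are symmetric under conjugation, so \eqref{eq:G} gives $|G(w+i\pi g)|>|G(w-i\pi g)|$. But \eqref{eq:baxter} at a zero says that these moduli are equal. Thus $y_*=0$.
\end{proof}

\begin{proposition}\label{prop:zeros}
For every $\mu\ge0$, all zeros of $P_\mu$ are imaginary.
\end{proposition}

\begin{proof}
The set of such $\mu$ contains $0$ by Lemma \ref{lem:massless} and is closed by Hurwitz's theorem. We show that it is open.

Consider $f_\mu(a)=P_\mu(a)e^{-Aa^\rho}$ in the sector $|\arg a|\le\pi/(2\rho)$. It is bounded by $CD_\mu$ on the positive axis by \eqref{eq:growth}, and on the two boundary rays by Lemma \ref{lem:unitary}. Each half of the sector has opening less than $\pi/\rho$. By the Phragm\'en--Lindel\"of principle, $|f_\mu|\le CD_\mu$ in the whole sector. On the positive axis we also have $f_\mu\ge f_0\ge C^{-1}$.

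Since $\rho<2$, we can fix $\phi\in(\pi/4,\pi/(2\rho))$. Suppose that $\mu_0$ is in our set. Then $\log(CD_{\mu_0}/|f_{\mu_0}|)$ is nonnegative and harmonic in the open sector, and bounded on the positive axis. Harnack's inequality is scale invariant, so $|f_{\mu_0}|$ is bounded away from zero on $|\arg a|\le\phi$.

By \eqref{eq:ginibre}, $f_\mu\to f_{\mu_0}$ uniformly on the positive axis as $\mu\to\mu_0$. By the two constants theorem, the convergence is uniform on $|\arg a|\le\phi$. So for $\mu$ close to $\mu_0$ there are no zeros in this sector, and Lemma \ref{lem:contract} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:finite}]
By Proposition \ref{prop:zeros} we may take $w_j=x_j>0$ in \eqref{eq:G}. This gives the product formula for $Q$, and Proposition \ref{prop:factor} gives the factorization. There are infinitely many zeros because $P_\mu\ge P_0$ on the positive axis, so that $P_\mu$ is not a polynomial.

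Let $n(x)$ be the odd counting function of the points $\pm x_j$. In the strip $|\Im w|<\pi g$ define an analytic function $\theta$ by $e^{i\theta(w)}=G(w-i\pi g)/G(w+i\pi g)$ and $\theta(0)=0$. Logarithmic differentiation of \eqref{eq:G} gives
\begin{equation}\label{eq:theta}
\theta'(w)=2\pi\int K(w-x)\,dn(x),\qquad K(x)=\frac{\sin2\pi g}{\pi(\cosh2x-\cos2\pi g)} .
\end{equation}
In particular $\theta'>0$ on $\R$. Baxter's equation reads
\[
\tau(x+\tfrac{i\pi}2)\,G(x)=G(x+i\pi g)\,(1+e^{i\theta(x)}),
\]
and $\tau(x+\frac{i\pi}2)\ge2$. Hence the real zeros of $G$ are simple and are exactly the solutions of $e^{i\theta(x)}=-1$.
\end{proof}

\section{The limit of large circumference}\label{sec:large}

We now prove Theorems \ref{th:main} and \ref{th:dirichlet}. We first find the distribution of the zeros, then the asymptotics of $Q$, and finally the constant $d(0)$.

\subsection{The distribution of the zeros}

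By the last proof, $n(x)$ is the integer nearest to $\theta(x)/2\pi$. Thus, almost everywhere,
\begin{equation}\label{eq:eps}
\epsilon(x):=\frac{\theta(x)}{2\pi}-n(x)=\frac1\pi\sum_{k\ge1}\frac{(-1)^{k-1}}k\sin k\theta(x),\qquad|\epsilon|\le\tfrac12 .
\end{equation}
The kernel $K$ is positive with integral $1-2g$. Therefore $n_1=\sum_{k\ge0}K^{*k}*\epsilon$ is well defined and odd, and $|n_1|\le1/(4g)$.

\begin{lemma}\label{lem:count}
We have $n(x)=N\sinh\rho x-n_1(x)$, where $N=\pi^{-1}\Lambda\sin\frac{\pi\rho}2$. For $|\Im u|<\frac\pi2$ and for $u=\frac{i\pi}2$,
\begin{equation}\label{eq:logQ}
\log\frac{Q(u)}{Q(0)}=\Lambda(\cosh\rho u-1)+\int_\R\ell_u'\,n_1\,dx,\qquad\ell_u(x)=\frac12\log\frac{\cosh(x-u)\cosh(x+u)}{\cosh^2x}.
\end{equation}
\end{lemma}

\begin{proof}
Jensen's formula and \eqref{eq:growth} give $n(x)=O(e^{\rho|x|})$. By \eqref{eq:theta} we have $\theta/2\pi=K*n$. So $n_0=n+n_1$ satisfies $n_0=K*n_0$.

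We use \cite[Theorem 146]{Tit}: if $0<c<c'$, $e^{c'|x|}K\in L^1$ and $e^{-c|x|}n_0\in L^2$, then such a solution is a finite sum of terms $Cx^pe^{-ikx}$, where $k$ is a zero of $1-\widehat K$ of order greater than $p$ with $|\Im k|\le c$. Here we take $\rho<c<c'<2$, and
\[
1-\widehat K(k)=1-\frac{\sinh((1-2g)\pi k/2)}{\sinh(\pi k/2)}=\frac{2\cosh(\pi k/(2\rho))\sinh(\pi gk/2)}{\sinh(\pi k/2)} .
\]
The only zeros with $|\Im k|<2$ are the simple zeros $\pm i\rho$. As $n_0$ is odd, $n_0=N\sinh\rho x$ for some real $N$.

The product formula says that $\log(Q(u)/Q(0))=\int\ell_u\,dn$. Differentiating twice in $u$ and using $\int e^{\rho x}\cosh^{-2}x\,dx=\pi\rho/\sin\frac{\pi\rho}2$, we get
\[
\int\ell_u(x)\,\rho\cosh\rho x\,dx=\frac{\pi(\cosh\rho u-1)}{\sin(\pi\rho/2)} .
\]
This extends to $u=i\pi/2$ by continuity. An integration by parts gives \eqref{eq:logQ} with $\pi N/\sin\frac{\pi\rho}2$ in place of $\Lambda$.

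To find $N$, let $u\to+\infty$. The integral in \eqref{eq:logQ} is $O(u)$. On the other hand, $\log Q(u)=A(\kappa\cosh u)^\rho+O(1)$ by \eqref{eq:ginibre} and Lemma \ref{lem:massless}. Hence
\begin{equation}\label{eq:Lambda}
\frac{\pi N}{\sin(\pi\rho/2)}=2A\Big(\frac\kappa2\Big)^\rho=\frac{\pi M}{\sin(\pi\rho/2)}=\Lambda .
\end{equation}
The second equality follows from the reflection formula for $\Gamma$, which in particular gives $(\pi\kappa/\Gamma(g))^2=\pi\mu\Gamma(1-g)/\Gamma(g)$.
\end{proof}

\subsection{Asymptotics of the partition functions}

\begin{proof}[Proof of Theorem \ref{th:main}]
The number $N$ is proportional to the original circumference, so we let $N\to\infty$. Fix $0<\gamma<\min(\pi g,\frac\pi4,\frac\pi2-\gamma_0)$. Then $\Re K>0$ in the strip $|\Im w|\le\gamma$. By Lemma \ref{lem:count}, for large $N$ every interval $[x-1,x+1]$ contains at least $N\cosh\rho x$ zeros. So \eqref{eq:theta} gives $\Im\theta\ge0$ in the upper half of this strip, and
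\[
\Im\theta(x+i\gamma)\ge cN\cosh\rho x .
\]
Let $f$ be analytic and exponentially decaying in the strip. The series \eqref{eq:eps} converges boundedly, so we may integrate it against $f$ term by term. Moving the contour for $e^{\pm ik\theta}$ to $\R\pm i\gamma$ gives
\begin{equation}\label{eq:shift}
\Big|\int f\epsilon\,dx\Big|\le C\int\big(|f(x+i\gamma)|+|f(x-i\gamma)|\big)e^{-cN\cosh\rho x}\,dx .
\end{equation}
Apply this to the translates of $K$ and $K'$. It follows that the odd function $r=n_1-\epsilon=\sum_{k\ge1}K^{*k}*\epsilon$ satisfies
\[
\|r\|_1+\|r'\|_\infty=O(e^{-cN}).
\]
For $|\Im u|\le\gamma_0$, the function $\ell_u'$ is bounded in the strip, uniformly in $u$. So \eqref{eq:logQ} and \eqref{eq:shift} give
\begin{equation}\label{eq:Qasym}
\log\frac{Q(u)}{Q(0)}=\Lambda(\cosh\rho u-1)+O(e^{-cN}).
\end{equation}

For $u=i\pi/2$ we have $\ell_u'(x)=2/\sinh2x$. The contribution of $r$ is still $O(e^{-cN})$, since $|r(x)|\le|x|\,\|r'\|_\infty$. The partial sums of \eqref{eq:eps} are uniformly $O(|\theta|)$ for $|\theta|\le\pi/2$, so we may again integrate term by term. This time the contour shift picks up half of the residue at $0$:
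\[
\int\frac{2\sin k\theta(x)}{\sinh2x}\,dx=\pi+O(e^{-ckN}).
\]
The integral in \eqref{eq:logQ} is therefore $\log2+O(e^{-cN})$. Since $Q(i\pi/2)=P_\mu(0)=1$, we obtain
\begin{equation}\label{eq:Q0}
\log Q(0)=\Lambda\big(1-\cos\tfrac{\pi\rho}2\big)-\log2+O(e^{-cN}).
\end{equation}
Inserting \eqref{eq:Qasym} and \eqref{eq:Q0} into $b(u,v)=Q(u)Q(v)/Q(0)$ proves the theorem.
\end{proof}

For Theorem \ref{th:dirichlet} we also need to know that a strong boundary interaction imposes the Dirichlet condition. This can be read off from the factorization at first order in $\mu$.

\begin{lemma}\label{lem:pin}
For every $\mu\ge0$ we have $P_\mu(a)/P_0(a)\to D_\mu$ as $a\to+\infty$.
\end{lemma}

\begin{proof}
Write $P_0(a)=p(a^2)$. Let $\E_a$ be $\E^N$ tilted by $F$ with $a_\pm=a>0$, and put
\[
J(a)=\int_{C_\infty}(2\sinh t)^{-2g}\,\E_a[\cos h(\zeta)]\,d^2\zeta .
\]
As a function of $(\mu,a_+,a_-)$, the limit $b$ is analytic near $\mu=0$, where it equals $p(a_+a_-)$. A single bulk particle of sign $\sigma$ forces the boundary charge to be $-2\sigma$. So by \eqref{eq:conditional}, the derivative $\partial_\mu\log b$ at $(0,ae^v,ae^{-v})$ is $2J(a)\cosh2v$.

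Fix $a$ and a real $v\neq0$, and define $u$ by $\kappa e^u=2a$. Then $a_+a_-=a^2+\frac12\kappa^2\cosh2v+O(\mu^2)$. The terms of order $\mu$ in the identity $b(u,v)/b(u,0)=P_\mu(\kappa\cosh v)/P_\mu(\kappa)$ give
\[
4\sin(\pi g)\,J(a)+\frac{p'(a^2)}{p(a^2)}=p'(0).
\]
Two beta integrals show that
\[
p'(0)=\frac{4\pi^2\,\Gamma(1-2g)}{\Gamma(1-g)^2}=4\sin(\pi g)\int_{C_\infty}(2\sinh t)^{-2g}\,d^2\zeta .
\]
Moreover $p'(a^2)/p(a^2)\to0$, since $p$ has order less than one and only negative zeros. Hence
\[
\int_{C_\infty}(2\sinh t)^{-2g}\,\E_a[1-\cos h(\zeta)]\,d^2\zeta\to0\qquad(a\to\infty).
\]
By \eqref{eq:conditional} and dominated convergence, $Z_L(\mu,a,a)/P_0(a)\to Z_L^D(\mu,0)$ for each $L$. Since $P_\mu\ge P_{\mu,L}$ by Lemma \ref{lem:ginibre}, the lower limit of $P_\mu/P_0$ is at least $Z_L^D(\mu,0)/Z_L(\mu,0,0)$. This tends to $D_\mu$ as $L\to\infty$. The upper bound is \eqref{eq:ginibre}.
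\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dirichlet}]
The first formula follows from Proposition \ref{prop:factor} and \eqref{eq:Qasym}. For the second, take $a=\kappa\cosh u$ with $u$ real. By \eqref{eq:Qasym}, \eqref{eq:Q0} and Lemma \ref{lem:massless},
\[
\log\frac{P_\mu(a)}{P_0(a)}=\Lambda\cosh\rho u-A(\kappa\cosh u)^\rho-\Lambda\cos\frac{\pi\rho}2+O(1),
\]
uniformly in $u$ and in large $\mu$. As $u\to\infty$, the difference of the first two terms tends to zero, by \eqref{eq:Lambda} and because $\rho<2$. Lemma \ref{lem:pin} finishes the proof.
\end{proof}

\appendix

\section{Auxiliary results}\label{app}

Here we supply the two estimates that were postponed. The first adapts the arguments of \cite{GP} and \cite[Section 3.2]{JSW} to particles of mixed dimension.

\begin{proof}[Proof of Lemma \ref{lem:onsager}]
We may assume that the list is neutral. By \eqref{eq:modes}, the kernel $-\log|2\sin\frac{z-z'}2|$ is positive semidefinite on measures of total mass zero. It is also harmonic off the diagonal. Spread each charge uniformly over a circle of radius $r_j\le\frac12$ around its point, the discs being disjoint. The mutual energies do not change, and the self-energies become $-\log r_j$. This gives Onsager's inequality
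\[
\Delta\le\prod_jr_j^{-g}.
\]

Let $z_j$ now be the position of the $j$th particle, reflected into $\Im z\ge0$. Put $d_j=2$ for a pair and $d_j=1$ for a single point. Let $\delta_j$ be the minimum of $1$, the distance from $z_j$ to the nearest other $z_k$, and, for a pair, $\Im z_j$. Reflection does not increase distances, so $\Delta\le C^n\prod_j\delta_j^{-gd_j}$. Next,
\[
\delta_j^{-gd_j}\le n^g+\mathbf 1_{\{d_j=2\}}(\Im z_j)^{-2g}+\sum_{k\ne j}|z_j-z_k|^{-gd_j}\,\mathbf 1\{z_k\text{ is nearest to }z_j,\ |z_j-z_k|^{d_j}\le1/n\}.
\]
Expand the product, and draw an arrow $j\to k$ when a term of the last sum is chosen. Outside a null set, the only cycles in a nearest neighbour graph have length two. There are at most $C^nn^{l+m}$ terms with $m$ such cycles and $l$ further arrows.

Integrate out, one after another, the particles that have an outgoing arrow and no incoming arrow. Each gives at most $Cn^{g-1}$. In a cycle, integrate first over the member with the larger $d_j$. The singularity is integrable because $g<\frac12$, and the cycle gives at most $Cn^{2g-1}$. Each of the remaining $n-l-2m$ particles gives at most $Cn^g$. The total is at most $C^nn^{gn}$.
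\end{proof}

\begin{proof}[Proof of the bounds in Lemma \ref{lem:massless}]
It suffices to consider large $y>0$. Let $V=e^x+ye^{gx}$, and define $x_0\le0$ by $ye^{gx_0}=C_0$, where $C_0$ is a large constant. Since $|V'|,|V''|\le V$,
\[
\int_{x_0}^\infty V^{-1/4}\,|(V^{-1/4})''|\,dx\le\frac{C}{g\sqrt{C_0}} .
\]
When this integral is small, the Liouville--Green theorem \cite[Chapter 6, Theorem 2.1]{Olv} states that the decaying solution is a multiple of $V^{-1/4}\exp(-\int\sqrt V)(1+\epsilon)$ on $[x_0,\infty)$, with $\epsilon$ and $V^{-1/2}\epsilon'$ uniformly small. Comparing with $2K_0(2e^{x/2})\sim\sqrt\pi\,e^{-x/4}\exp(-2e^{x/2})$, we get
\[
\psi(x_0)\asymp-\psi'(x_0)\asymp\exp\Big(\int_\R(\sqrt V-e^{x/2})\,dx-\int_{-\infty}^{x_0}\sqrt V\,dx\Big),
\]
uniformly in $y$. For $x\le x_0$ we have $V\le(C_0+1)e^{g(x-x_0)}$. So the last integral is bounded, and $-\psi'(-\infty)\asymp\psi(x_0)$ by convexity and Gronwall's inequality. Finally, the substitution $t=ye^{-x/\rho}$ gives
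\[
\int_\R(\sqrt V-e^{x/2})\,dx=\rho\,y^{\rho/2}\int_0^\infty t^{-\rho/2-1}(\sqrt{1+t}-1)\,dt=\frac{\Gamma(1-\frac\rho2)\Gamma(\frac{\rho-1}2)}{\sqrt\pi}\,y^{\rho/2}=Aa^\rho .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} C. Ahn and R. I. Nepomechie, Finite size effects in the XXZ and sine-Gordon models with two boundaries, \emph{Nucl. Phys. B} 676 (2004).

\bibitem{BPT} Z. Bajnok, L. Palla and G. Tak\'acs, Finite size effects in boundary sine-Gordon theory, \emph{Nucl. Phys. B} 622 (2002); arXiv:hep-th/0108157.

\bibitem{BS} Z. Bajnok and Zs. Simon, Solving topological defects via fusion, \emph{Nucl. Phys. B} 802 (2008).

\bibitem{BW} R. Bauerschmidt and C. Webb, The Coleman correspondence at the free fermion point, \emph{J. Eur. Math. Soc.} 26 (2024).

\bibitem{BLZ} V. V. Bazhanov, S. L. Lukyanov and A. B. Zamolodchikov, Quantum field theories in finite volume: excited state energies, \emph{Nucl. Phys. B} 489 (1997).

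\bibitem{BLZ2} V. V. Bazhanov, S. L. Lukyanov and A. B. Zamolodchikov, Spectral determinants for Schr\"odinger equation and $Q$-operators of conformal field theory, \emph{J. Stat. Phys.} 102 (2001).

\bibitem{dB} N. G. de Bruijn, The roots of trigonometric integrals, \emph{Duke Math. J.} 17 (1950).

\bibitem{BR} D. B\"ucher and I. Runkel, Integrable perturbations of conformal field theories and Yetter--Drinfeld modules, \emph{J. Math. Phys.} 55 (2014).

\bibitem{DDV} C. Destri and H. J. de Vega, New thermodynamic Bethe ansatz equations without strings, \emph{Phys. Rev. Lett.} 69 (1992).

\bibitem{DT} P. Dorey and R. Tateo, Anharmonic oscillators, the thermodynamic Bethe ansatz and nonlinear integral equations, \emph{J. Phys. A} 32 (1999).

\bibitem{FZZ} V. Fateev, A. Zamolodchikov and Al. Zamolodchikov, Boundary Liouville field theory I, arXiv:hep-th/0001012.

\bibitem{FLS} P. Fendley, F. Lesage and H. Saleur, Solving 1d plasmas and 2d boundary problems using Jack polynomials and functional relations, \emph{J. Stat. Phys.} 79 (1995); arXiv:hep-th/9409176.

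\bibitem{Fro} J. Fr\"ohlich, Classical and quantum statistical mechanics in one and two dimensions: two-component Yukawa and Coulomb systems, \emph{Comm. Math. Phys.} 47 (1976).

\bibitem{FP} J. Fr\"ohlich and Y. M. Park, Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems, \emph{Comm. Math. Phys.} 59 (1978).

\bibitem{GZ} S. Ghoshal and A. Zamolodchikov, Boundary S matrix and boundary state in two-dimensional integrable quantum field theory, \emph{Int. J. Mod. Phys. A} 9 (1994).

\bibitem{Gin} J. Ginibre, General formulation of Griffiths' inequalities, \emph{Comm. Math. Phys.} 16 (1970).

\bibitem{GP} J. Gunson and L. S. Panta, Two-dimensional neutral Coulomb gas, \emph{Comm. Math. Phys.} 52 (1977).

\bibitem{JSW} J. Junnila, E. Saksman and C. Webb, Imaginary multiplicative chaos: moments, regularity and connections to the Ising model, \emph{Ann. Appl. Probab.} 30 (2020); arXiv:1806.02118.

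\bibitem{LRV} H. Lacoin, R. Rhodes and V. Vargas, A probabilistic approach of ultraviolet renormalization in the boundary sine-Gordon model, \emph{Probab. Theory Related Fields} 185 (2023).

\bibitem{LMSS} A. LeClair, G. Mussardo, H. Saleur and S. Skorik, Boundary energy and boundary states in integrable quantum field theories, \emph{Nucl. Phys. B} 453 (1995).

\bibitem{LZ} S. L. Lukyanov and A. B. Zamolodchikov, Quantum sine(h)-Gordon model and classical integrable equations, \emph{J. High Energy Phys.} 07 (2010) 008.

\bibitem{MMP} A. Messager, S. Miracle-Sol\'e and C. Pfister, Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model, \emph{Comm. Math. Phys.} 58 (1978).

\bibitem{Olv} F. W. J. Olver, \emph{Asymptotics and Special Functions}, Academic Press, 1974.

\bibitem{Ons} L. Onsager, Electrostatic interaction of molecules, \emph{J. Phys. Chem.} 43 (1939).

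\bibitem{Run} I. Runkel, Non-local conserved charges from defects in perturbed conformal field theory, \emph{J. Phys. A} 43 (2010).

\bibitem{Sam} L. \v Samaj, Surface tension of an ideal dielectric--electrolyte boundary: exactly solvable model, \emph{J. Stat. Phys.} 103 (2001).

\bibitem{SJ} L. \v Samaj and B. Jancovici, Surface tension of a metal--electrolyte boundary: exactly solvable model, \emph{J. Stat. Phys.} 103 (2001).

\bibitem{Tit} E. C. Titchmarsh, \emph{Introduction to the Theory of Fourier Integrals}, 2nd ed., Oxford University Press, 1948.

\bibitem{Zam} Al. B. Zamolodchikov, Mass scale in the sine-Gordon model and its reductions, \emph{Int. J. Mod. Phys. A} 10 (1995).

\end{thebibliography}

\end{document}
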